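\documentclass[aps,prl,reprint,amsmath,amssymb,nofootinbib]{revtex4-2}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\fl}{\mathfrak f}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\begin{document}
\title{The torus partition function of the percolation backbone:\\ transcendental exponents as Virasoro primaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The backbone exponent of critical planar percolation is a transcendental number, and its place in conformal field theory has been unclear. For site percolation on the triangular lattice we compute the scaling limit of the backbone partition function on the torus. This is the probability that a cluster wraps in both directions and cannot be severed at a single site along a given cycle. The answer is an integer combination of Virasoro characters at central charge zero. The backbone exponent and each of its infinitely many complex companions appear as scalar primaries of multiplicity one. All other weights, including those with spin, are rational. We also prove that the operator passing from one layer of the backbone to the next commutes with two Virasoro algebras, and that its eigenvalue has poles at the transcendental weights.
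\end{abstract}
\maketitle

\textit{Introduction.---}
The backbone of a percolation cluster is the part that carries current: its points are joined to the electrodes by two disjoint paths. The corresponding exponent was long known only numerically, for instance from transfer matrices~\cite{JZJ}. Nolin, Qian, Sun and Zhuang~\cite{NQSZ} found that it equals $\xi=(\theta_1^2-1)/12=0.35666\ldots$, where $\theta_1=2.2978\ldots$ is a zero of
\begin{equation}\label{eq:Xi}
 \Xi(\theta)=\sin\frac{2\pi\theta}{3}+\frac{\sqrt3}{4}\,\theta .
\end{equation}
This number is transcendental. It is absent from the torus spectrum of Di Francesco, Saleur and Zuber~\cite{DSZ}, on which the conformal field theory (CFT) of loop models is built~\cite{Full}. Sun, Xu and Zhuang~\cite{SXZ} showed that the non-real zeros of $\Xi$ govern the corrections to the backbone crossing probability of an annulus, and suggested that they all belong to the spectrum of a CFT. Cai, Jin, Sun and Wu~\cite{CJSW} recently obtained disk two-point functions from Liouville quantum gravity (LQG) through a KPZ relation for conformal blocks. They note that their method extends to the backbone, and they leave its CFT interpretation open.

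Annulus and disk amplitudes do not reveal the operator content. An exponent enters them multiplied by a boundary amplitude, which can be any number, and fields with spin do not enter at all. States are counted by a trace, that is, by a partition function on the torus. The torus is listed in~\cite{SXZ} as out of reach of the LQG method used there. We know of no prediction for the backbone in this geometry.

In this Letter we compute this partition function, in Eq.~\eqref{eq:Zbb} below. After stating the results, we derive a Virasoro relation which converts annulus probabilities into laws of conformal radii, and a trace formula which converts these laws into torus probabilities. We then apply both to the backbone. The only exact inputs are the two annulus formulas of~\cite{SXZ} recalled in \eqref{eq:SXZ}. The lattice estimates and the elementary computations are in the Supplementary Material (SM).

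\textit{Main results.---}
Let $\mathbb T$ be the triangular lattice. Let $\delta\in\C$ tend to $0$ along a sequence for which $1\in\delta\mathbb T$, and choose $\tau_\delta\in\delta\mathbb T$ with $\tau_\delta\to\tau$, $\operatorname{Im}\tau>0$. Color the sites of the torus $\delta\mathbb T/(\Z+\tau_\delta\Z)$ black or white, independently and with equal probabilities. Let $\cX$ be the event that the closed black paths generate the homology of the torus.

Call a closed lattice path \emph{horizontal} if it is homologous to the period $1$. Any primitive homology class can be brought to this position by a modular transformation. Let $\fl$ be the smallest number of visits to black sites made by a horizontal path. By Menger's theorem, $\fl$ is the largest number of disjoint black paths joining the two ends of the periodically colored cylinder $\delta\mathbb T/\Z$. On $\cX$ we have $\fl\ge1$, and $\fl\ge2$ is the backbone event.

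Put $q=e^{2\pi i\tau}$ and $\ell=-\log|q|$, and let $\eta$ be the Dedekind function. Write
\begin{equation}
 \chi_{a,b}=\frac{q^{a^2/24}\,\bar q^{\,b^2/24}}{|\eta(\tau)|^2},\qquad
 \chi_\theta=\frac{|q|^{\theta^2/12}}{|\eta(\tau)|^2}.
\end{equation}
Thus $\chi_{a,b}$ is the character of the product of two $c=0$ Verma modules with weights $(a^2-1)/24$ and $(b^2-1)/24$, and $\chi_\theta=\chi_{\theta,\theta}$. Let $\Theta$ be the set of nonzero zeros of $\Xi$, modulo sign. It consists of $2$, $\theta_1$ and infinitely many non-real numbers~\cite{SXZ}.

\smallskip\noindent\textbf{Theorem 1.} \emph{For every $\tau$,}
\begin{equation}\label{eq:red}
 \boxed{\lim_{\delta\to0}\Pp[\cX,\ \fl=1]=\sum_{j\ge1}\chi_{3j/2}-\sum_{\theta\in\Theta}\chi_\theta ,}
\end{equation}
\emph{and $\Pp[\cX,\ \fl\ge2]$ converges to}
\begin{equation}\label{eq:Zbb}
 \boxed{
 \begin{aligned}
 Z_{\rm bb}&=\sum_{\theta\in\Theta}\chi_\theta-\sum_{j\ge1}\chi_{3j}-\sum_{m\ge1,\,e\in\Z}\chi_{2m+3e,\,2m-3e}\\
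 &\quad+\sum_{m\ge1,\,e\in\Z}\chi_{4m+3e/2,\,4m-3e/2}.
 \end{aligned}}
\end{equation}
\emph{All the series converge absolutely.}
\smallskip

The term $\theta=2$ cancels against $\chi_{2,2}$. Every other element of $\Theta$ is transcendental: $\theta_1$ by~\cite{NQSZ}, and the non-real ones by the Gelfond--Schneider theorem. The remaining terms of \eqref{eq:Zbb} have rational weights and integer spins. So each transcendental zero gives a scalar primary of weight $(\theta^2-1)/24$, with multiplicity one and a full Verma tower of descendants. In particular $Z_{\rm bb}=|q|^{\xi}-|q|^{2/3}+O(|q|)$. At $\tau=i$, the two limits are $0.2215\ldots$ and $0.0880\ldots$.

Theorem 1 follows from the law of the number of layers of the backbone. Map the cylinder to $\C^*$ by $e^{2\pi iz}$, so that the second period acts as multiplication by $q_\delta=e^{2\pi i\tau_\delta}$. A \emph{circuit} $C$ is a simple lattice cycle around $0$. We write $C\preceq C'$ if $\inn C'\subset\inn C$. For $d\in\{0,1\}$, a \emph{$d$-cut} is a circuit with at most $d$ black sites; we say \emph{cut} when $d$ is fixed.

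A black circuit meets a cut in at most one site, so the two are comparable for $\preceq$. Among the black circuits $C\succeq\Gamma$ inside a cut $\Gamma$ there is an outermost one, which we call the \emph{rim} of $\Gamma$. By comparability, the rims are totally ordered and any two of them have a cut between them. Let $M_d$ be the number of rims modulo multiplication by $q_\delta$. Then $M_d\ge1$ if and only if $\fl\le d$ and there is a black horizontal path.

From now on $\theta$ and $\lambda$ are related by $\theta^2=1-12\lambda$. Set
\begin{equation}\label{eq:phi}
 \varphi_0(\lambda)=\frac1{4\cos^2\frac{\pi\theta}3},\qquad
 \varphi_1(\lambda)=1-\frac{\sin\pi\theta}{2\cos\frac{\pi\theta}3\;\Xi(\theta)} .
\end{equation}

\noindent\textbf{Theorem 2.} \emph{For $d\in\{0,1\}$ and $m\ge1$,}
\begin{equation}\label{eq:law}
 \lim_{\delta\to0}\Pp[M_d=m]=\frac{\ell\,\rho_{d,m}(\ell)}{m\prod_{n\ge1}|1-q^n|^2},
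\end{equation}
\emph{where $\rho_{d,m}$ is the continuous function on $(0,\infty)$ with Laplace transform $\varphi_d(\lambda)^m$.}
\smallskip

The case $d=0$ agrees with the Coulomb gas predictions of~\cite{DSZ,Pinson}. We need it as an ingredient; our subject is $d=1$.

The last result exhibits the Virasoro modules. Let $\D$ be the unit disk and $A_t=\{e^{-t}<|z|<1\}$, and normalize moduli by $\md A_t=t$. A random simply connected domain $D$ with $0\in D\subset\D$ is called \emph{natural} if, for some function $G$,
\begin{equation}\label{eq:natural}
 \Pp[L\subset D]=G(\md(\D\setminus L))
\end{equation}
for every continuum $L\ni0$ with connected complement. These events form a $\pi$-system and determine the law of $D$, as in Werner's study of self-avoiding loops~\cite{Werner}. We transport $D$ conformally to a random subdomain $D^U$ of any simply connected $U\ni0$. Define
\[
\begin{gathered}
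 \mathsf PF(U)=\E F(D^U),\qquad \varphi_D(\lambda)=\E\,\CR(D)^\lambda,\\
 T_Dg(t)=\E\big[g(\md(D\setminus e^{-t}\overline\D));\ e^{-t}\overline\D\subset D\big],
\end{gathered}
\]
where $\CR$ is the conformal radius seen from $0$. Note that $T_D1=G$.

Let $D_\varepsilon$ be the domain obtained by moving the boundary of $D$ by $w\mapsto w-\varepsilon w^{n+1}$. For $n\in\Z$, define $L_n$ and $\bar L_n$ by
\[ F(D_\varepsilon)=F(D)+\varepsilon L_nF(D)+\bar\varepsilon\bar L_nF(D)+o(\varepsilon). \]
We use the following facts from Baverez and Jego~\cite{BJ}. These operators form two commuting Virasoro algebras with $c=0$. The function $\CR^{-2h}$ is primary of weights $(h,h)$. Its descendants of total level $k$ are $\CR^{-2h-k}$ times polynomials in the Taylor coefficients of the normalized Riemann map and their conjugates. In particular they are $O(\CR^{-2h-k})$.

Finally, put $\Pi(t)=\prod_{n\ge1}(1-e^{-2nt})$ and
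\[ \widehat g(\lambda)=\int_0^\infty e^{-\lambda t}\,\Pi(t)g(t)\,\dd t. \]

\noindent\textbf{Theorem 3.} \emph{Let $D$ be natural. Every descendant $F$ of $\CR^{-2h}$ of total level less than $-2h$ satisfies $\mathsf PF=\varphi_D(-2h)F$. For bounded Borel $g$ and $\lambda\ge1$,}
\begin{equation}\label{eq:kpz}
 \boxed{\widehat{T_Dg}(\lambda)=\varphi_D(\lambda)\,\widehat g(\lambda).}
\end{equation}
\emph{The scaling limit of the interior of the first rim in $\D$ is natural, and for it $\varphi_D=\varphi_d$.}
\smallskip

For $d=1$, the continued eigenvalue $\varphi_1(-2h)$ has a simple pole at $h=(\theta^2-1)/24$ for each $\theta\in\Theta\setminus\{2\}$. Equation~\eqref{eq:kpz} is the annulus counterpart of the KPZ relation of~\cite{CJSW}. Relations of this kind were obtained for particular loops from LQG in~\cite{ARS,SXZ}, and from a formal spectral expansion in~\cite{JSW}. The proof below is direct.

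\textit{Derivation of the Virasoro relation \eqref{eq:kpz}.---}
We first show that $\mathsf P$ commutes with $L_{-n}$ and $\bar L_{-n}$. Let $F$ be a descendant with $F=O(\CR^{p})$, $p>n\ge1$, and suppose that $\mathsf PF=\varphi F$. The map $w\mapsto w-\varepsilon w^{1-n}$ is conformal outside a disk of radius $\varrho=O(|\varepsilon|^{1/n})$. By \eqref{eq:natural}, it carries the law of $D^U$ restricted to $\{\varrho\overline\D\subset D^U\}$ to the corresponding restriction of the law of $D^{U_\varepsilon}$. On the discarded events, $F=O(\varrho^p)=o(\varepsilon)$ by Koebe's theorem. Hence
\[ \varphi F(U_\varepsilon)=\E\big[F((D^U)_\varepsilon);\ \varrho\overline\D\subset D^U\big]+o(\varepsilon). \]
For domains with $\CR$ larger than a fixed multiple of $\varrho$, we have $|F(D_\varepsilon)-F(D)|=O(|\varepsilon|\CR^{p-n})$; see SM, Sec.~F. The other domains contribute $o(\varepsilon)$. Dominated convergence gives $\mathsf PL_{-n}F=\varphi L_{-n}F$, and likewise for $\bar L_{-n}$. Starting from $F=\CR^{-2h}$ and $\varphi=\varphi_D(-2h)$, the first assertion of Theorem 3 follows by induction.

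Next we expand a character in descendants. Fix $h<-1/24$, so that the Gram matrices $B$ of the Verma module are invertible. Consider the components of the Ishibashi state~\cite{Ishibashi},
\[ I_n=\sum_{|\nu|=|\nu'|=n}B^{-1}(\nu,\nu')\,L_{-\nu}\bar L_{-\nu'}\CR^{-2h}. \]
They satisfy $L_jI_n=\bar L_{-j}I_{n-j}$ and $\bar L_jI_n=L_{-j}I_{n-j}$ for $j\ge1$, with $I_n=0$ for $n<0$. The vector field $\varepsilon w^{j+1}-\bar\varepsilon r^{2j}w^{1-j}$ is tangent to the circle $|w|=r$. Taking $r=1$ shows that $(L_j-\bar L_{-j})F$ vanishes at $\D$ for every $F$ and $j$. Therefore $L_{-\nu}\bar L_{-\nu'}\CR^{-2h}$ takes the value $B(\nu,\nu')$ at $\D$. So $I_n(\D)=p(n)$, the number of partitions of $n$.

We claim that, for small $r$ and $s=\md(D\setminus r\overline\D)$,
\begin{equation}\label{eq:char}
 \frac{e^{-2hs}}{\Pi(s)}=\sum_{n\ge0}r^{2h+2n}I_n(D).
\end{equation}
By SM, Sec.~F, the left side has such an expansion with some coefficients $I'_n$, each equal to $\CR^{-2h-2n}$ times a polynomial. The flow of the above vector field preserves $s$. Hence the $I'_n$ obey the same relations as the $I_n$. If $I'_j=I_j$ for all $j<n$, then $I'_n-I_n$ is killed by all $L_j$ and $\bar L_j$ with $j\ge1$. These flows act transitively on jets of normalized maps, so $I'_n-I_n$ is a multiple of $\CR^{-2h-2n}$. It vanishes at $\D$, which proves the claim.

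Let now $t=t_D(s)$ solve $\md(D\setminus e^{-t}\overline\D)=s$. By a change of variable, $\widehat{T_Dg}(\lambda)=\int_0^\infty g(s)J(s)\,\dd s$ with
\[ J(s)=\E\big[e^{-\lambda t_D(s)}\,\Pi(t_D(s))\,t_D'(s)\big]. \]
Put $x=e^{-2s}$ and $X=e^{-2t}$. By SM, Sec.~F, $x^{-\lambda/2}J$ is an analytic function of $x\in[0,1)$. The coefficient of $x^{\lambda/2+N}$ in $J(s)/\Pi(s)$ is the residue at $0$ of $x^hJ(s)\Pi(s)^{-1}\dd x/x$, where $h=-\lambda/2-N$. We compute this residue in the variable $X$, using \eqref{eq:char}. If $\Pi(t)=\sum_n\Pi_nX^n$, it equals
\[
\begin{aligned}
 \sum_{n\le N}\Pi_{N-n}\,\E I_n(D)&=\varphi_D(-2h)\sum_{n\le N}\Pi_{N-n}\,p(n)\\
 &=\varphi_D(\lambda)\,\delta_{N0}.
\end{aligned}
\]
The first assertion of the theorem applies here because $2n\le 2N<-2h$. Thus $J(s)=\varphi_D(\lambda)e^{-\lambda s}\Pi(s)$ for large $s$, and for all $s$ by analyticity. This proves \eqref{eq:kpz}.

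\textit{Derivation of the trace formula.---}
Let $\cU$ be the space of univalent maps $f:\D\to\C$ with $f(0)=0$, with the locally uniform topology. Let $S\subset\cU$ be the compact class with $f'(0)=1$. The next statement is a fixed point formula in the spirit of Atiyah--Bott and Ruelle~\cite{AB,Ruelle}. The fixed point is the Koenigs map.

\smallskip\noindent\textbf{Proposition 4.} \emph{Let $\beta$ be a finite measure on pairs $(F,k)$, where $F\in S$, $k:\cU\to[0,1]$ is continuous, and $F$ is bounded unless $k\equiv0$. Let $\nu$ be a measure on maps $\zeta\in\cU$ with $\zeta(\D)\Subset\D$, invariant under rotation of the argument. Suppose that for all $h\in S$ and all Borel $\Phi\ge0$,}
\begin{equation}\label{eq:cov}
 \iint k(e^{-w}h)\,\Phi(e^wF)\,\dd\beta\,\dd^2w=\int\Phi(h\circ\zeta)\,\dd\nu,
\end{equation}
\emph{where $w$ runs over $\C/2\pi i\Z$. Then $-\log|\zeta'(0)|$ has a continuous density $\rho$ under $\nu$, and for $0<|q|<1$,}
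\begin{equation}\label{eq:trace}
 2\pi\int k(F/q)\,\dd\beta=\frac{\rho(-\log|q|)}{\prod_{n\ge1}|1-q^n|^2}.
\end{equation}

\emph{Proof.} Let $j_NF\in\C^{N-1}$ be the list of Taylor coefficients of $F$ of orders $2,\dots,N$. Choose a Borel right inverse $\sigma:j_NS\to S$. If $F\in S$ is bounded, then $j_NF$ is an interior point of $j_NS$, because we may compose $F$ on the left with any polynomial close to the identity.

Let $\psi\ge0$ be continuous with compact support in $\{\operatorname{Re}w<0\}$. Let $\phi_\epsilon$ be the uniform probability density on the $\epsilon$-ball of $\C^{N-1}$. Define
\[ Q_{N,\epsilon}=\int_{j_NS}\!\dd a\iint\psi(w)\,k(e^{-w}\sigma(a))\,\phi_\epsilon(a-j_NF)\,\dd\beta\,\dd^2w. \]
Since $S$ is compact, any maps $h_N\in S$ with $|j_Nh_N-j_NF|\le1/N$ converge to $F$. Letting $\epsilon\to0$ and then $N\to\infty$, bounded convergence gives
\begin{equation}\label{eq:lhs}
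 Q_{N,\epsilon}\to\iint\psi(w)\,k(e^{-w}F)\,\dd\beta\,\dd^2w.
\end{equation}

On the other hand, apply \eqref{eq:cov} with $h=\sigma(a)$ and write $y=\zeta'(0)$. This gives
\[ Q_{N,\epsilon}=\int\psi(\log y)\int_{j_NS}\phi_\epsilon(a-\Lambda_\zeta a)\,\dd a\,\dd\nu, \]
where $\Lambda_\zeta a=j_N(\sigma(a)\circ\zeta/y)$. The map $\Lambda_\zeta$ is affine and triangular in $a$, with diagonal entries $y,\dots,y^{N-1}$. Its fixed point is the jet of the Koenigs map $F_\zeta=\lim_n y^{-n}\zeta^{\circ n}\in S$. This map is bounded, since $F_\zeta=F_\zeta\circ\zeta/y$ and $\zeta(\D)\Subset\D$. The fixed point is therefore interior to $j_NS$. So the inner integral is at most $\prod_{n<N}|1-y^n|^{-2}$, and it converges to this number as $\epsilon\to0$.

By \eqref{eq:cov}, $\nu$ gives finite mass to the set where $\psi(\log y)>0$. Hence the limit in \eqref{eq:lhs} equals $\int\psi(\log y)\prod_{n\ge1}|1-y^n|^{-2}\dd\nu$. Since $\psi$ is arbitrary and $\arg y$ is uniform under $\nu$, we obtain \eqref{eq:trace}. \hfill$\square$

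\textit{Application to the backbone.---}
Fix $d$. For an annulus $A$ around $0$, let $N(A)$ be the largest $j$ such that $A$ contains
\[ \Gamma_1\preceq C_1\preceq\dots\preceq\Gamma_j\preceq C_j, \]
with cuts $\Gamma_i$ and black circuits $C_i$. For a simply connected $V\ni0$, the \emph{$V$-rims} are the rims of the cuts contained in $V$, numbered from the outside. They form a terminal segment of the chain of all rims, and exactly $N(V\setminus L)$ of them surround $L$. Whether $C$ is the $i$-th $V$-rim depends only on the sites of $V$ lying on or outside $C$.

\textit{Conformal radii.}
Color the infinite cylinder independently. We show in SM, Sec.~C, that the interior of the $i$-th $\D$-rim converges in law to a natural domain $D_i$. So does the interior of the outermost black circuit in $\D$, with limit $D_*$. Let $G_i$ and $G_*$ be their functions in \eqref{eq:natural}. Let $g_d(t)$ be the limiting probability that $A_t$ contains a $d$-cut. By color symmetry $G_*=g_0$. We also show that
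\begin{equation}\label{eq:markov}
 G_1=T_{D_*}g_d,\qquad G_{i+1}=T_{D_1}G_i\qquad\text{a.e.}
\end{equation}
By Menger's theorem, $1-g_0$ and $1-g_1$ are the probabilities of one and of two disjoint black crossings of $A_t$. Both were found in~\cite{SXZ}, and SM, Sec.~E, computes their transforms:
\begin{equation}\label{eq:ghat}
 \frac{\widehat g_0}{\widehat 1}=\frac1{2\cos\frac{\pi\theta}3},\qquad
 \frac{\widehat g_1}{\widehat 1}=2\cos\frac{\pi\theta}3-\frac{\sin\pi\theta}{\Xi(\theta)}.
\end{equation}
Taking $g=1$ in \eqref{eq:kpz} gives $\varphi_D=\widehat G/\widehat1$ for every natural domain. Together with \eqref{eq:markov}, this yields $\varphi_{D_1}=\widehat g_0\widehat g_d/\widehat1^{\,2}=\varphi_d$ and
\begin{equation}\label{eq:Di}
 \E\,\CR(D_i)^\lambda=\varphi_d(\lambda)^i .
\end{equation}
This completes the proof of Theorem 3.

\textit{Closing the cylinder.}
Fix $m\ge1$. For a simply connected $U\ni0$ and a circuit $C$, define
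\[ b(U,C)=\sup_V\,\md(U\setminus\overline V). \]
The supremum is over the Jordan domains $V\Subset U$ for which $C$ is a $V$-rim of index at least $m$, and it is $0$ if there is none. Let $u$ be a nondecreasing Lipschitz function, equal to $0$ near $0$ and to $1$ on $[\epsilon,\infty)$.

To each rim $C$ of the independently colored cylinder we attach a pair $(f,k)$. Here $f\in\cU$ is a Riemann map onto $\inn C$ with uniformly distributed $\arg f'(0)$, and
\[ k(h)=u\big(b(h(\D),C)\big),\qquad h\in\cU. \]
Let $\mm_\delta$ be the intensity measure of these pairs.

For a fixed circuit $C$, put $U_C=q_\delta^{-1}\inn C$. The variable $b(U_C,C)$ vanishes unless $C\subset U_C$. In that case it depends only on the sites of $U_C\setminus\inn C$, which is a fundamental domain of the torus. So it has the same law for the periodic coloring as for the independent one. Choose continuous compactly supported $\omega_\delta\ge0$ whose translates by $\Z\log|q_\delta|$ sum to $1$, with $\omega_\delta$ converging uniformly inside a fixed support. Summing over $C$ gives the exact identity
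\begin{equation}\label{eq:closing}
 \E_{\rm torus}\sum_{C}u\big(b(U_C,C)\big)=\int\omega_\delta(\log|f'(0)|)\,k(f/q_\delta)\,\dd\mm_\delta,
\end{equation}
where $C$ runs over the rims modulo $q_\delta$.

On the torus, $b(U_C,C)>0$ forces $M_d\ge m$. Conversely, suppose that $M_d\ge m$. By Lemma A(i) in SM, with probability tending to one as $r\to0$, every rim is followed by a cut at distance at least $r$ from it which precedes the next rim. Apply this to the rim $q_\delta^{-1}C$, and let $V$ contain that cut and stay at distance $r/2$ from $\partial U_C$. Then $C$ is the $M_d$-th $V$-rim. The extremal length bound in the flat metric gives $b(U_C,C)\ge{\rm const}\cdot r^2$. Since $M_d$ has bounded moments, the left side of \eqref{eq:closing} differs from $\E[M_d;M_d\ge m]$ by a quantity whose upper limit in $\delta$ tends to $0$ with $\epsilon$. This holds locally uniformly in $\tau$.

We show in SM, Sec.~D, that $\mm_\delta$ converges along a subsequence to a measure $\dd^2w\otimes\beta$, where $f=e^wF$. The limit satisfies the hypotheses of Proposition 4 with some $\nu=\nu_u$. Moreover, as $u$ increases to $1$ on $(0,\infty)$, the law of $\zeta(\D)$ under $\nu_u$ converges to $\sum_{i\ge m}{\rm Law}(D_i)$, in total variation on each set $\{\CR\ge c\}$.

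We have $\int\omega_\delta(\operatorname{Re}w)\,\dd^2w\to2\pi\ell$. By \eqref{eq:trace}, the right side of \eqref{eq:closing} tends to $\ell\rho_u(\ell)\prod_n|1-q^n|^{-2}$, where $\rho_u$ is the density associated with $\nu_u$. Every $\tau$ can be approximated by periods of the same sequence of lattices. So the previous paragraphs show that $\rho_u$ converges locally uniformly. The limit is a continuous density of $\sum_{i\ge m}{\rm Law}(-\log\CR(D_i))$, and it gives the limit of $\E[M_d;M_d\ge m]$. This limit does not depend on the subsequence. Subtracting the result for $m+1$ from that for $m$ and using \eqref{eq:Di} proves Theorem 2.

\textit{The characters.}
Sum \eqref{eq:law} over $m$, which is allowed because $M_d$ has uniform tails. It follows that $\prod_n|1-q^n|^2\lim\Pp[M_d\ge1]$ is a continuous function of $\ell$ with Laplace transform
\[ -\partial_\lambda\sum_{m\ge1}\frac{\varphi_d^m}{m}=\partial_\lambda\log(1-\varphi_d). \]
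This logarithmic derivative is the reason for the integer multiplicities. The function $1-\varphi_d$ is a ratio of entire functions of $\lambda$ of order $1/2$. By Hadamard's theorem, the transform is the sum of $1/(\lambda-\lambda_j)$ over its zeros, minus the same sum over its poles. These points satisfy $\operatorname{Im}\theta=O(\log|\theta|)$ as $\theta\to\infty$, so we may invert term by term. Since $e^{\lambda\ell}\prod_n|1-q^n|^{-2}=\chi_\theta$, Eq.~\eqref{eq:phi} gives
\begin{align}
 \lim\Pp[M_0\ge1]&=\sum_{n\ge1,\,3\nmid n}\chi_n-2\sum_{j\ge0}\chi_{3j+3/2},\label{eq:M0}\\
 \lim\Pp[M_1\ge1]&=\sum_{n\ge1}\chi_n-\sum_{j\ge0}\chi_{3j+3/2}-\sum_{\theta\in\Theta}\chi_\theta.\label{eq:M1}
\end{align}
Exactly one of three things happens on the torus: $\cX$, its white analogue, or both colors wrap in one common primitive class and in no other. Hence $\{\cX,\fl=1\}=\{M_1\ge1\}\setminus\{M_0\ge1\}$, and \eqref{eq:red} is the difference of \eqref{eq:M1} and \eqref{eq:M0}. Summing \eqref{eq:M0} over all primitive classes gives $\lim\Pp[\cX]$; see \eqref{eq:cross} in SM. Subtracting \eqref{eq:red} from it gives \eqref{eq:Zbb}. This proves Theorem 1.

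\textit{Conclusion.---}
We have determined the operator content of the backbone in the sense in which~\cite{DSZ} describes that of the loop model, namely through a torus partition function. The transcendental zeros of $\Xi$ are Virasoro primaries, each counted once, and their descendants are realized as functions of the shape of a backbone layer. The rational part of \eqref{eq:Zbb} contains negative multiplicities. The same is true of the Coulomb gas expression \eqref{eq:cross} for ordinary percolation.

Two questions remain open. First, we have not constructed an operator product expansion for the transcendental primaries, so crossing symmetry is not addressed here. Second, our argument needs cuts and black circuits to be comparable, which fails for cuts with two or more black sites. It therefore does not cover the higher monochromatic exponents recently found by Cai~\cite{Cai}.

\clearpage
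\onecolumngrid
\section*{Supplementary Material}

All annuli below surround $0$. Distances are measured in compact parts of the cylinder or of $\C^*$, where the two metrics are comparable.

\subsection*{A. Arm estimates and separation}

We use the following standard estimates~\cite{SW,Nolin}. For some $\alpha>0$, six disjoint arms of both colors cross from scale $r$ to scale $R$ with probability $O((r/R)^{2+\alpha})$. The same bound holds for four disjoint arms in a half-plane. By the RSW and BK inequalities, the number of disjoint crossings of a fixed annulus has exponential tails, uniformly in $\delta$. So does the number of clusters of diameter at least $R$ meeting a fixed compact set.

The cuts between successive rims lie, apart from their black site, in distinct white clusters. Hence $N(A)$, $M_d$, and the number of rims with conformal radius in a fixed compact interval all have bounded moments.

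Fix a compact region. Let $\mathcal G(r,R)$ be the event that no annulus with radii $10r$ and $R$ centered in this region is crossed by six paths of both colors which are disjoint and monochromatic apart from one common exceptional site. Discarding the dyadic shell that contains this site costs a factor $O(\log(R/r))$ in the six-arm bound. A union bound gives
\[ \lim_{r\to0}\limsup_{\delta\to0}\Pp[\mathcal G(r,R)^c]=0 . \]
This holds on the cylinder and on the torus. We always take $R$ small compared with the diameter of the circuits.

\medskip\noindent\textbf{Lemma A.} \emph{On $\mathcal G(r,R)$, the following hold in the given region.}

\emph{(i) If $C\preceq C'$ are consecutive rims, there is a cut $\Gamma$ with $C\preceq\Gamma\preceq C'$ at distance at least $r$ from $C$.}

\emph{(ii) Suppose an annulus $A$ contains a cut and a black circuit inside that cut, both at distance at least $2R$ from $\partial A$. Then $A$ contains a cut lying outside the innermost black circuit of $A$ and at distance at least $r$ from it.}

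\medskip\emph{Proof.} In (i), put $C_0=C$ and $E=C'$. In (ii), let $C_0$ be the innermost black circuit and $E$ the outer boundary of $A$. In both cases we are given a cut $\Gamma$ between $C_0$ and $E$. By extremality of $C_0$ and planar duality, a white path starts next to each site of $C_0$, on the side opposite to $\Gamma$. In (i) it leads to the cut defining $C$ and continues along it. In (ii) it leads to the inner boundary of $A$.

Suppose the conclusion fails. Then either $E$ comes within $r$ of $C_0$, or Menger's theorem gives $d+1$ disjoint black paths from $E$ to the $r$-neighborhood of $C_0$. One of these paths avoids $\Gamma$. In either case there is a point $x$ within $r$ of $C_0$, lying on or beyond $\Gamma$, from which a black path runs to $E$; in (i) we continue it along $E$. The cut $\Gamma$ passes within $r$ of $x$. So six paths run from near $x$ to distance $R$: this black path, the two halves of $\Gamma$, the two halves of $C_0$, and the white path. They are disjoint and monochromatic apart from the black site of $\Gamma$. This contradicts $\mathcal G(r,R)$. \hfill$\square$

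\subsection*{B. Comparison of lattices}

A \emph{model} on an annulus $\Omega$ is the image, under a fixed conformal map, of percolation on $\delta\mathbb T$ in a planar annulus or in an annulus going around the cylinder. Let $X(A)$ stand for $N(A)$, or for the indicator that $A$ contains a black circuit, or for the indicator that $A$ contains a cut.

\medskip\noindent\textbf{Lemma B.} \emph{Consider two models on $\Omega$ and finitely many pairs of annuli $A\Subset A'\Subset\Omega$. The models can be coupled so that, with probability tending to one as their meshes tend to $0$, $X(A)$ in the first model is at most $X(A')$ in the second, for every pair.}

\medskip\emph{Proof.} \emph{Quads.} In the plane, the joint law of the crossing events of finitely many quads converges to a conformally invariant limit, which is continuous in the quads~\cite{Smirnov,CN,GPS,SS}. So in every simply connected part of $\Omega$, both models have this limit.

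We also use the factorization theorem of Schramm and Smirnov~\cite[Theorem 1.19]{SS}. It states that, in the limit, the crossing events in a domain are measurable with respect to the crossings of quads avoiding a given piecewise smooth curve. Apply it in a simply connected neighborhood of a quad, with the real axis as the curve. The crossing of the quad is then approximated by a function of finitely many quads of that neighborhood which avoid $\mathbb R$. The limiting error is the same in both models. The components of $\Omega\setminus\mathbb R$ are simply connected, and quads in different components are independent. Hence the two models have the same limiting law for any finite family of quads in $\Omega$. (A similar use of this theorem for planar annuli appears in~\cite{SXZ}.) We may therefore couple them so that, with probability tending to one, they agree on any given finite family.

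\emph{Arms.} Let $A^-\Subset A$ be smooth annuli, and let $B^-\Subset B\Subset A$ be disks, possibly empty. Suppose that in one model a monochromatic path crosses $A$ inside $W=A\setminus B$. We claim that, with high probability, a path of the same color crosses $A^-$ and avoids $B^-$ in the other model.

Fix a small $R$. Call a path of this color in $W$ of diameter at most $2R$ a \emph{step}. Choose a crossing made of the fewest steps, and erase its loops. Consider two of its points $y,y'$ near $A^-$ with $|y-y'|<r$. If they belong to steps whose indices differ by at least $3$, minimality forbids a connection between them inside $W\cap B(y,R)$. Let $s$ be the distance from $y$ to $\partial W$, bounded below by $r$ and above by $R$. Then there are six arms from scale $r$ to scale $s$, and four half-plane arms from scale $s$ to scale $R$. Summing over dyadic $s$, the probability that this happens anywhere is $O\big(\sum_s s\,r^{-2}(r/R)^{2+\alpha}\big)$, which tends to $0$ with $r$. So we may assume that any two such points are joined by a subpath of diameter at most $6R$.

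Take the part of the path which crosses a slight enlargement of $A^-$. Consider the union of the squares of a grid of side $r/4$ that it meets. Any closed curve in this union can be deformed, within distance $7R$ of the path, into the path itself, which is an arc. Filling the holes of the union therefore gives a simply connected polygon within distance $7R$ of the path. For small $R$ it avoids $B^-$. One component of its intersection with $A^-$ is a quad that joins the two boundaries of $A^-$ and is crossed by the path. This quad belongs to a finite family depending only on $r$ and the annuli. The claim follows.

\emph{Circuits and cuts.} A monochromatic circuit exists if and only if no path of the other color crosses the annulus. So the claim proves the lemma for black circuits and for $0$-cuts.

For $1$-cuts, suppose that $A'$ has no $1$-cut in the second model. It is then crossed by two disjoint black paths. Choose a smooth annulus $A^0$ with $A\Subset A^0\Subset A'$. Cover $\overline A$ by finitely many disks $B^-$ of radius $r$, and let $B$ be the concentric disks of radius $2r$. If every black crossing of $A^0$ met some given $B$, there would be a circuit that is white outside $B$. Both black paths would have to enter $B$, which gives six arms. So on $\mathcal G(r,R)$, for each $B$ there is a black crossing of $A^0$ avoiding it. By the claim, in the first model there is, for each $B^-$, a black crossing of $A$ avoiding it. Thus $A$ has no $1$-cut.

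\emph{Patterns.} Suppose that $N(A)\ge j$ in the first model. By Lemma A(i), we can choose the $j$ pairs $(\Gamma_i,C_i)$ at mutual distance at least $r$. They lie well inside $j$ disjoint polygonal annuli in $A'$, taken from a finite family. Apply Lemma A(ii) in each of these annuli, at a smaller scale. We obtain $2j$ nested polygonal annuli with disjoint closures, again from a finite family, which contain cuts and black circuits alternately. The previous step transfers each of them to the second model, with a small enlargement. As $N(A)$ is tight, the lemma follows. \hfill$\square$

\subsection*{C. Natural domains and the relations \eqref{eq:markov}}

By Lemma B, for each $i$ there is a nondecreasing left-continuous function $G_i$ with the following property. In every model, and for every annulus $A$ of modulus $t$ that is compactly contained in the annulus of the model, all limit points of $\Pp[N(A)\ge i]$ lie in $[G_i(t),G_i(t+)]$. By the RSW estimates, $G_i(\infty)=1$. The same holds for cuts and black circuits, and there the limits are the planar ones of~\cite{SXZ}.

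The $i$-th $\D$-rim surrounds $L$ exactly when $N(\D\setminus L)\ge i$. Let $D_i$ be a subsequential limit in law of its interior, in the Carath\'eodory topology. The event $\{L\subset D_i\}$ is open, and it is the increasing union of the events $\{L'\subset D_i\}$ over $L'\Supset L$. Hence $\Pp[L\subset D_i]=G_i(\md(\D\setminus L))$. This determines the limit, and shows that it is natural. The same argument applies to $D_*$.

Let $C$ be the first $\D$-rim. Given $C$, the sites strictly inside it are independent and unbiased. We have $N(A_t)\ge i+1$ if and only if the region between $C$ and the inner boundary of $A_t$, including $C$, contains $i$ pairs. Couple the lattices so that $\inn C\to D_1$ almost surely. Using annuli compactly contained in $D_1\setminus e^{-t}\overline\D$ gives $G_{i+1}(t+)\ge T_{D_1}G_i(t)$.

Conversely, by Lemma A(i), with high probability the $i$ pairs can be chosen at distance at least $r$ from $C$. The interior of the first cut is then connected, contains $0$, and is at distance at least $r$ from $C$. For small $\delta$ it lies in a compact subset of $D_1$ that depends only on $r$ and $D_1$. Hence $G_{i+1}(t)\le T_{D_1}G_i(t')$ for every $t'>t$. Since $G_{i+1}$ is monotone, this proves the second relation in \eqref{eq:markov}.

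For the first relation, note that $N(A_t)\ge1$ if and only if $A_t$ contains a cut outside its innermost black circuit. Apply the inversion $z\mapsto e^{-t}/z$, which produces another model and makes this circuit the outermost one. The same argument then applies, with Lemma A(ii) in place of Lemma A(i).

\subsection*{D. The limit of $\mm_\delta$}

\emph{Compactness.} For a Jordan domain $V\ni0$, consider the function $h\mapsto u(\md(h(\D)\setminus\overline V))$ on $\cU$, defined as $0$ unless $\overline V\subset h(\D)$. These functions are equicontinuous. Indeed, a positive value forces $V\subset h(r_0\D)$ with $r_0=r_0(u)<1$, by Gr\"otzsch's theorem. If $h'$ is close to $h$, then $h'(\D)\supset h(r_1\D)$ and $h(\D)\supset h'(r_1\D)$ with $r_1$ close to $1$. A radial stretch of $\{r_0<|z|<1\}$ onto $\{r_0<|z|<r_1\}$ changes the modulus by a factor close to $1$.

Each $k$ is a supremum of such functions. So all the $k$ lie in one compact set $\mathcal K$ of continuous functions on $\cU$, invariant under dilations and rotations. By Sec.~A, the measures $\mm_\delta$ on $\cU\times\mathcal K$ are locally bounded. Pass to a subsequence along which they converge vaguely, for all $m$ and for a sequence of cutoffs $u$. Call the limit $\mm$.

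The measure $\mm_\delta$ is invariant under the lattice translations, which become dense in $\C^*$. So $\mm$ is invariant under $(f,k)\mapsto(af,k(\cdot/a))$ for all $a\in\C^*$. Hence $\mm=\dd^2w\otimes\beta$ with $f=e^wF$ and $\beta$ finite. If $k(h)>0$, then $f(\D)\subset h(r_0\overline\D)$. In particular $F$ is bounded unless $k\equiv0$.

\emph{Covariance.} Let $\nu^h$ be the $f$-marginal of $k(h)\,\mm$, and put $\nu_u=\nu^{\rm id}$. Equation~\eqref{eq:cov} says that $\nu^h$ is the image of $\nu_u$ under $\zeta\mapsto h\circ\zeta$. The argument of $f'(0)$ is uniform given $f(\D)$. So it suffices to compare the masses of the sets $\{L\subset f(\D)\}$, for continua $L$ with $0$ in their interior.

Let $U=h(\D)$. The number of rims $C$ that surround $L$ and satisfy $b(U,C)>s$ is
\[ n(L,s)=\max\big\{(N(V\setminus L)-m+1)_+:\ \md(U\setminus\overline V)>s\big\}. \]
The lattice mass of $\{L\subset f(\D)\}$ is $\int\E\,n(L,s)\,\dd u(s)$. Let $n'$ be the same quantity for the image under $h$ of the cylinder model in $\D$. For $s'>s$, compactness gives finitely many domains $V$ with modulus greater than $s$, such that every $V\supset L$ with modulus greater than $s'$ is compactly contained in one of them. Lemma B and the moment bounds then give
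\[ \limsup_{\delta\to0}\E\,n(L',s')\le\liminf_{\delta\to0}\E\,n'(L,s)\qquad\text{for }L'\Supset L,\ s'>s, \]
and the same with $n$ and $n'$ exchanged. Integrate against $\dd u$, then let $s'-s\downarrow0$ and $L'\downarrow L$. The two limiting masses agree, which proves \eqref{eq:cov}.

\emph{Removing the cutoff.} If $k({\rm id})>0$, then $C$ is a $\D$-rim of index at least $m$. So the law of $\zeta(\D)$ under $\nu_u$ is dominated by $\sum_{i\ge m}{\rm Law}(D_i)$. Let $V=r\D\supset L$ with $r<1$. As soon as $u(\md(\D\setminus\overline V))=1$, the mass of $\{L\subset\zeta(\D)\}$ is at least $\sum_{i\ge m}G_i(\md(V\setminus L))$. As $r\uparrow1$, this tends to $\sum_{i\ge m}\Pp[L\subset D_i]$, which is finite. The convergence therefore holds in total variation on $\{L\subset\zeta(\D)\}$. By Koebe's theorem it holds on each set $\{\CR\ge c\}$.

\subsection*{E. Transforms of the annulus formulas, and the event $\cX$}

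In our notation, Theorems 1.1 and 1.2 of~\cite{SXZ} state that
\begin{equation}\label{eq:SXZ}
\begin{aligned}
 \Pi(t)(1-g_0(t))&=\sum_{\theta\in\frac32+3\Z_{\ge0}}\frac{-\sqrt3}{2\cos\frac{\pi\theta}2}\;e^{-t(\theta^2-1)/12},\\
 \Pi(t)(1-g_1(t))&=\sum_{\theta\in\Theta\setminus\{2\}}\frac{-\sqrt3\,\sin\frac{\pi\theta}3\,\sin\frac{\pi\theta}2}{\cos\frac{2\pi\theta}3+\frac{3\sqrt3}{8\pi}}\;e^{-t(\theta^2-1)/12}.
\end{aligned}
\end{equation}
Euler's pentagonal theorem gives $\Pi(t)=\sum_{n\ge1}\big(\frac{12}{n}\big)e^{-t(n^2-1)/12}$, where $\big(\frac{12}{n}\big)$ is the Kronecker symbol.

The zeros of $\Xi$ are simple. Indeed, a double zero would satisfy $\theta^2=\frac{16}3(1-\frac{27}{64\pi^2})$, so $\theta=\pm2.259\ldots$, and $\Xi$ does not vanish there. At large zeros, $e^{2\pi|\operatorname{Im}\theta|/3}\asymp|\theta|$. The coefficients in the second line of \eqref{eq:SXZ} are thus $O(|\theta|^{1/4})$. So all three series can be Laplace transformed term by term.

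Put $Y=2\cos(\pi\theta/3)$ and
\[ H=\frac{2\sqrt3\,\pi\sin\frac{\pi\theta}3}{\theta\cos\frac{\pi\theta}2},\qquad
 K=Y-\frac{\sin\pi\theta}{\Xi(\theta)}=\frac{\sin\frac{\pi\theta}3+\frac{\sqrt3}2\,\theta\cos\frac{\pi\theta}3}{\Xi(\theta)}. \]
The functions $H$, $H(1-1/Y)$ and $H(1-K)$ are meromorphic in $\lambda$. The poles of $H$ are at $\theta\equiv\pm1\pmod6$, where $Y=K=1$, so they cancel in the two products. The function $K$ is regular at $\theta=0$ and $\theta=2$. Using $\dd\lambda=-\theta\,\dd\theta/6$, one checks that the poles and residues in $\lambda$ of the three functions are exactly the exponents and coefficients of $\Pi$, $\Pi(1-g_0)$ and $\Pi(1-g_1)$, respectively.

On the squares $\max(|\operatorname{Re}\theta|,|\operatorname{Im}\theta|)=3n+3/4$ we have $|\Xi|\ge c\,(|\theta|+e^{2\pi|\operatorname{Im}\theta|/3})$ for large $n$. All three functions are therefore $O(|\theta|^{-1/2})$ on these squares. By Cauchy's theorem, each equals the sum of its polar parts. Hence $\widehat1=H$, $\widehat g_0=H/Y$ and $\widehat g_1=HK$, which is \eqref{eq:ghat}.

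\medskip
We turn to $\cX$. For $g>0$ define
\[ Z^{g}_{k,l}=\sqrt{\frac g{\operatorname{Im}\tau}}\;\frac{e^{-\pi g|k+l\tau|^2/\operatorname{Im}\tau}}{|\eta(\tau)|^2},\qquad Z(g)=\sum_{k,l\in\Z}Z^g_{k,l}. \]
Poisson summation in $k$ gives
\[ Z(g)=\sum_{e,m\in\Z}\chi_{\sqrt{6g}\,m+\sqrt{6/g}\,e,\ \sqrt{6g}\,m-\sqrt{6/g}\,e}. \]
It also turns \eqref{eq:M0} into $\sum_{k\in\Z}(\cos\frac{2\pi k}3-\cos\pi k)Z^{2/3}_{k,0}$. For any other primitive class, the same formula holds with the multiples of that class in place of $(k,0)$, because $\sqrt{\operatorname{Im}\tau}\,|\eta(\tau)|^2$ is modular invariant.

Wrapping in a class of large norm forces many disjoint crossings of one of two fixed annuli. So these classes have small total probability, uniformly in $\delta$. Summing over the classes and using color symmetry,
\[ 1-2\lim\Pp[\cX]=\sum_{k,l}\Big(\cos\frac{2\pi\gcd(k,l)}3-\cos\pi\gcd(k,l)\Big)Z^{2/3}_{k,l}
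 =\frac{Z(6)-Z(\frac23)}2-\Big(Z(\tfrac83)-Z(\tfrac23)\Big). \]
Now $Z(6)$ is the sum of $\chi_{a,b}$ over integers with $b\equiv a\pmod{12}$, and $Z(2/3)$ is the sum over $b\equiv5a\pmod{12}$. Their difference equals $2\big|\sum_{n\ge1}\big(\frac{12}n\big)q^{n^2/24}\big|^2/|\eta|^2=2$. Therefore
\begin{equation}\label{eq:cross}
 \lim_{\delta\to0}\Pp[\cX]=\frac{Z(\frac83)-Z(\frac23)}2
 =\sum_{j\ge1}\big(\chi_{3j/2}-\chi_{3j}\big)+\sum_{m\ge1,\,e\in\Z}\big(\chi_{4m+3e/2,\,4m-3e/2}-\chi_{2m+3e,\,2m-3e}\big),
\end{equation}
in agreement with~\cite{Pinson}.

\subsection*{F. Analytic dependence}

Scale $D$ so that $\CR(D)=1$. Its Riemann map then lies in the compact class $S$, and $D\supset\frac14\D$.

\emph{Deformations.} For $n\ge1$, cut off the vector field $w^{1-n}$ smoothly inside the annulus $\{\frac1{16}<|w|<\frac18\}$. This gives a quasiconformal map $D\to D_\varepsilon$ that is the identity near $0$. Its Beltrami coefficient is $O(\varepsilon)$, analytic in $\varepsilon$, and supported in that annulus. By the Ahlfors--Bers theorem~\cite{AhB}, the Riemann map of $D_\varepsilon$ depends real-analytically on $\varepsilon$ near $0$, uniformly over $S$. Undoing the scaling replaces $\varepsilon$ by $\varepsilon\,\CR^{-n}$. This gives the bound $|F(D_\varepsilon)-F(D)|=O(|\varepsilon|\CR^{p-n})$ used in the main text.

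\emph{The modulus.} Let $\gamma:D\to\D$ be the inverse of the Riemann map. The Green function of $D$ is $-\log|w-w'|+\mathcal H(w,w')$, where
\[ \mathcal H(w,w')=\log\big|1-\gamma(w)\overline{\gamma(w')}\big|-\log\Big|\frac{\gamma(w)-\gamma(w')}{w-w'}\Big|. \]
The function $\mathcal H$ is given by a power series which converges while $|w|$ and $|w'|$ are smaller than the inradius of $D$. Its coefficients $\mathcal H_{jk}$ are polynomials in the Taylor coefficients of $\gamma$ and their conjugates, and $\mathcal H_{00}=0$.

The modulus $s=\md(D\setminus r\overline\D)$ is the minimal Green energy of a real measure of total mass one on the circle $|w|=r$. In terms of the Fourier coefficients $\mu_j$ of the measure, with $\mu_0=1$, this energy is
\[ -\log r+\sum_{j\ge1}\frac{|\mu_j|^2}{j}+\sum_{j,k\in\Z}\mathcal H_{jk}\,r^{|j|+|k|}\mu_j\mu_k . \]
The quadratic part is positive definite. It is a compact perturbation of $\sum_j|\mu_j|^2/j$ which depends analytically on $r$ and continuously on $D$. So $s+\log r$ is an analytic function of $r$ on $[0,\text{inradius})$. It is even in $r$, by the substitution $\mu_j\mapsto(-1)^j\mu_j$. It vanishes at $r=0$, and its Taylor coefficients are polynomials in the $\mathcal H_{jk}$. This gives the form of the expansion used for \eqref{eq:char}.

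By Gr\"otzsch's inequality, $\dd s/\dd\log r\le-1$. Also $s\to0$ as $r$ approaches the inradius. We can therefore invert: $r^2=x\,a_D(x)$, where $x=e^{-2s}\in[0,1)$, and $a_D$ is positive and analytic with $a_D(0)=1$. By compactness of $S$, for each $x_0<1$ the functions $a_D^{\pm1}$ extend analytically and boundedly to a complex neighborhood of $[0,x_0]$ that does not depend on $D$.

Undoing the scaling gives $X=\CR^2x\,a_D(x)$. We have $X\le x$ on $[0,1)$, because $D\subset\D$. So the integrand of $x^{-\lambda/2}J$ is analytic and uniformly bounded on such a neighborhood. Hence $x^{-\lambda/2}J$ is analytic on $[0,1)$, and its Taylor coefficients at $0$ may be computed under the expectation.

\end{document}
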